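\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[breaklinks]{hyperref}
\renewcommand{\P}{\mathscr P}
\newcommand{\e}{\varepsilon}
\renewcommand{\d}{\delta}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathfrak B}
\newcommand{\En}{\mathcal E}
\newcommand{\M}{\mathcal M}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\rand}{\mathrm{rand}}
\newcommand{\eqdef}{\stackrel{\mathrm{def}}{=}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\setminus}{\smallsetminus}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
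\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Monotone barycenters and metric Markov cotype]{Monotone barycenters, metric Markov cotype and Lipschitz extension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Metric Markov cotype is characterized by a monotonicity property of barycenters. It is deduced that every $p$-barycentric metric space has metric Markov cotype $p$ and satisfies Ball's extension theorem, with no Wasserstein continuity assumption on the barycenter. The trace class, and every other predual of a von Neumann algebra, is shown to have metric Markov cotype $2$, so Lipschitz maps into it extend from arbitrary subsets of Hilbert space. For Banach lattices, metric Markov cotype is shown to coincide with Rademacher cotype. Nonlinear spectral calculus is extended from Ces\`aro averages to powers.
\end{abstract}

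\maketitle

\section{Introduction}

The aim of this article is to give a necessary and sufficient condition for a metric space to have {\em metric Markov cotype}, and to verify it in new cases. This invariant goes back to Ball~\cite{Ball}. It is the property of a target space that underlies both his Lipschitz extension theorem and the nonlinear spectral calculus of~\cite{MN14}. The main theorem of Mendel and Naor in~\cite{MN13} derives it from the existence of a barycenter map with two properties: a form of uniform convexity, and Lipschitz continuity in a Wasserstein metric.

We replace these two hypotheses by a single bi-Lipschitz invariant one. Among the spaces with the second property, which include all Banach spaces, the new condition is equivalent to metric Markov cotype. A randomized version of it is equivalent to metric Markov cotype in every metric space.

The condition follows from the first hypothesis alone, so the second one can be removed from the theorem of Mendel and Naor. It can be removed from the resulting Lipschitz extension theorem as well, by using Brouwer's theorem in place of the Hahn--Banach theorem. The condition also holds in many spaces that are not uniformly convex. It was recently proved that $\ell_1$ has metric Markov cotype $2$~\cite{OAI}. We obtain this for all noncommutative $L_1$ spaces, and we determine the metric Markov cotype of every Banach lattice.

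The subsections below contain the definitions, the precise statements and a comparison with earlier work. Throughout, $p\in[1,\infty)$, metric spaces have at least two points, and $a\lesssim b$ means that $a\le Cb$ for a universal constant $C$.

\subsection{Markov type and metric Markov cotype}

Let $A=(a_{ij})$ be an $n$ by $n$ stochastic matrix that is reversible relative to a probability vector $\pi$, that is, $\pi_ia_{ij}=\pi_ja_{ji}$. For points $x=(x_1,\ldots,x_n)$ in a metric space $(X,d)$, write
$$
\En_A(x)\eqdef\sum_{i,j=1}^n\pi_ia_{ij}d(x_i,x_j)^p.
$$
The Markov type $p$ constant $M_p(X)$ is the infimum of those $M$ such that $\En_{A^t}(x)\le M^pt\,\En_A(x)$ for all such $n,\pi,A,x$ and all $t\in\N$. The metric Markov cotype $p$ constant $N_p(X)$ is the infimum of those $N$ such that for all $n,\pi,A,x,t$ one can find $y=(y_1,\ldots,y_n)\in X^n$ with
\begin{equation}\label{eq:cotype}
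\sum_{i=1}^n\pi_id(x_i,y_i)^p+t\,\En_A(y)\le\frac{N^p}{t}\sum_{s=1}^t\En_{A^s}(x).
\end{equation}
The space has the corresponding property when the constant is finite.

\subsection{Barycentric metric spaces}

Let $\P_X$ be the set of finitely supported probability measures on $X$. A {\em barycenter map} is a mapping $\beta:\P_X\to X$ with $\beta(\d_x)=x$ for all $x\in X$. In the terminology of~\cite{MN13}, $X$ is {\em $W_p$ barycentric} with constant $\Gamma$ if it has a barycenter map that is $\Gamma$-Lipschitz for the Wasserstein $p$ metric. Banach spaces have this property with $\Gamma=1$. The space $X$ is {\em $p$-barycentric} with constant $K$ if it has a barycenter map such that for all $z\in X$ and $\mu\in\P_X$,
\begin{equation}\label{eq:pbary}
d(z,\beta(\mu))^p+\frac1{K^p}\int d(\beta(\mu),x)^p\,d\mu(x)\le\int d(z,x)^p\,d\mu(x).
\end{equation}
By~\cite[Thm.~1.5]{MN13}, if one map has both properties then $N_p(X)\lesssim\Gamma K$.

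For $L:X\to\R$ and a finitely supported signed measure $\sigma$ on $X$, write $\langle L,\sigma\rangle=\int L\,d\sigma$.

\begin{definition}[monotonically $p$-barycentric space]\label{def:mono}
A metric space $(X,d)$ is monotonically $p$-barycentric with constant $K\in(0,\infty)$ if for every finite $V\subseteq\P_X$ there are points $\B(\mu)\in X$ and functions $L_\mu:X\to\R$, indexed by $\mu\in V$, such that
\begin{equation}\label{eq:boundary}
\d_x\in V\implies \B(\d_x)=x\quad\text{and}\quad L_{\d_x}=K^pd(x,\cdot)^p,
\end{equation}
and
\begin{equation}\label{eq:mono}
\forall\,\mu,\nu\in V,\qquad d(\B(\mu),\B(\nu))^p\le\langle L_\mu-L_\nu,\nu-\mu\rangle.
\end{equation}
The infimum of these $K$ is denoted $b_p(X)$. We define $b_p^\rand(X)$ in the same way, except that the $\B(\mu)$ may be random variables on a common finite probability space, \eqref{eq:boundary} holds surely, and the left hand side of~\eqref{eq:mono} is replaced by its expectation.
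\end{definition}

Condition~\eqref{eq:mono} says that $\mu\mapsto-L_\mu$ is a monotone operator whose monotonicity controls the motion of the barycenter. In Hilbert space one can take $\B(\mu)$ to be the mean of $\mu$ and $L_\mu(x)=\frac12\|x-\B(\mu)\|^2$.

The right hand side of~\eqref{eq:mono} does not decrease if $L_{\d_x}$ is increased away from $x$. It is therefore enough to require in~\eqref{eq:boundary} that $L_{\d_x}(x)=0$ and that $L_{\d_x}\le K^pd(x,\cdot)^p$ on the supports of the measures in $V$. In particular, a bijection of distortion $D$ changes $b_p$ by a factor of at most $D$. Testing~\eqref{eq:mono} on two point masses shows that $b_p(X)\ge b_p^\rand(X)\ge\frac12$.

\subsection{A characterization of metric Markov cotype}

\begin{theorem}\label{thm:char}
Every metric space $X$ satisfies
$$
b_p^\rand(X)\le N_p(X)\le48\,b_p^\rand(X)\le48\,b_p(X).
$$
If $X$ is $W_p$ barycentric with constant $\Gamma$ then also $b_p(X)\le\Gamma N_p(X)$. In particular, a Banach space has metric Markov cotype $p$ if and only if it is monotonically $p$-barycentric.
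\end{theorem}

Randomization cannot be avoided in general: the sphere $S^2$ has $N_2(S^2)<\infty$ and $b_2(S^2)=\infty$, as explained in Remark~\ref{rem:sphere}.

\begin{theorem}\label{thm:bary}
Suppose that~\eqref{eq:pbary} holds for all $z\in X$ and all $\mu\in\P_X$ supported on at most two points. Then $b_p(X)\le2K$, and hence $N_p(X)\le96K$.
\end{theorem}

Thus both the $W_p$ hypothesis and the factor $\Gamma$ can be dropped from~\cite[Thm.~1.5]{MN13}. Since only two-point measures are needed, Theorem~\ref{thm:bary} applies directly to the $p$-uniformly convex geodesic spaces of~\cite{NS}, where $p\ge2$.

\subsection{Noncommutative $L_1$ spaces and Banach lattices}

Mendel and Naor asked whether $\ell_1$ has metric Markov cotype $2$~\cite[Question~1.15]{MN13}. The preprint~\cite{OAI} proves that it does, and the same result for $L_1$ is announced in~\cite{Nao26} as joint work of Mendel and Naor. The proof in~\cite{OAI} combines the representation of $\ell_1$ metrics by cuts with a cubic smoothing that appears in the work of Cheng, Wang and Xiang~\cite{CWX}. Cuts are not available for matrices, and the proof of the next theorem uses a different barycenter.

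\begin{theorem}\label{thm:vN}
The predual $\M_*$ of every von Neumann algebra $\M$ satisfies $b_2(\M_*)\le12$. In particular, the Schatten trace class $S_1$ and the dual of every $C^*$-algebra have metric Markov cotype $2$.
\end{theorem}

The closest result for $S_1$ that we know of is due to Jiao, Luo and Wu~\cite{JLW}. They proved that it has sharp metric cotype $2$, which is a different invariant.

\begin{theorem}\label{thm:lattice}
For $q\in[2,\infty)$, a real Banach lattice has metric Markov cotype $q$ if and only if it has Rademacher cotype $q$.
\end{theorem}

Some structural hypothesis is needed here, since by~\cite[Thm.~1.14]{MN13} there is a closed subspace of $\ell_1$ that has no finite metric Markov cotype. The barycenter in the proof of Theorem~\ref{thm:lattice} is that of~\cite{OAI}. What is new is an order-valued estimate for it, which can be combined with an arbitrary lattice norm. We were not able to prove the following natural noncommutative counterpart.

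\begin{question}
If $E$ is a symmetric sequence space of cotype $2$, does the unitary ideal $S_E$ have metric Markov cotype $2$?
\end{question}

\subsection{Calculus for nonlinear spectral gaps}

For an $n$ by $n$ symmetric stochastic matrix $A$, let $\gamma_+(A,d^p)$ be the infimum of those $\gamma\in(0,\infty]$ such that all $f,g:\{1,\ldots,n\}\to X$ satisfy
$$
\frac1{n^2}\sum_{i,j=1}^nd(f(i),g(j))^p\le\frac\gamma n\sum_{i,j=1}^na_{ij}d(f(i),g(j))^p.
$$
Metric Markov cotype controls $\gamma_+$ for the Ces\`aro averages of $A$~\cite{MN14}. The corresponding problem for the powers of $A$ was left open in~\cite[Sec.~1.4]{MN13}. There it is shown that $\gamma_+(A^t,d^p)^{1/p}\lesssim\Gamma\max\{1,p\gamma_+(A,d^p)/t\}$ for spaces that are $W_p$ barycentric and also $p$-barycentric with $K=1$.

\begin{theorem}\label{thm:powers}
For every metric space $(X,d)$, every symmetric stochastic matrix $A$ and every $t\in\N$,
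$$
\gamma_+(A^t,d^p)\le(10N_p(X))^p\max\left\{1,\frac{\gamma_+(A,d^p)}t\right\}.
$$
\end{theorem}

When $X=\R$ and $p=2$ the two sides have the same order of magnitude.

\subsection{Lipschitz extension}

\begin{theorem}\label{thm:ext}
Let $X$ have Markov type $p$ and let $Y$ be monotonically $p$-barycentric. If $Z\subseteq X$ and $f:Z\to Y$ is Lipschitz, then for every finite $S\subseteq X$ there is $F:S\to Y$ that agrees with $f$ on $S\cap Z$ and satisfies
$$
\|F\|_\Lip\le3M_p(X)b_p(Y)\|f\|_\Lip.
$$
\end{theorem}

Together with Theorem~\ref{thm:char}, this recovers the generalized Ball extension theorem~\cite[Thm.~1.11]{MN13}. Together with Theorem~\ref{thm:bary}, it gives the constant $6KM_p(X)$ for every target that is $p$-barycentric with constant $K$. The earlier bound~\cite[Cor.~1.12]{MN13} was $O(\Gamma^2KM_p(X))$, and it required the target to be $W_p$ barycentric too.

As in~\cite{MN13}, extension to all of $X$ requires some compactness. Let $e(X,Y)$ be the infimum of those $C$ such that every Lipschitz map from a subset of $X$ to $Y$ extends to $X$ with its Lipschitz constant multiplied by at most $C$.

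\begin{corollary}\label{cor:ext}
We have $e(X,Y)\le3M_p(X)b_p(Y)$ if closed balls in $Y$ are compact, or if $Y$ is a Banach space and there is a norm one projection of $Y^{**}$ onto $Y$. Consequently:
\begin{enumerate}
\item For every von Neumann algebra $\M$ we have $e(\ell_2,\M_*)\le36$, and $e(L_r,\M_*)\lesssim\sqrt r$ for $r\in[2,\infty)$.
\item If $X$ has Markov type $q\in[2,\infty)$ and $Y$ is a Banach lattice of Rademacher cotype $q$, then $e(X,Y)<\infty$.
\end{enumerate}
\end{corollary}

For the commutative target $L_1$, the finiteness of $e(\ell_2,L_1)$ was a question of Ball. It was settled by Naor~\cite{Nao26}, see also~\cite{OAI}, and the bound $e(L_r,L_1)\lesssim\sqrt r$ is announced in~\cite{Nao26}.

\section{Electrical networks of measures}

The two lemmas in this section apply to $b_p$ and also, after taking expectations, to $b_p^\rand$.

\begin{lemma}\label{lem:error}
Suppose that for every finite $V\subseteq\P_X$ and every $\e>0$ one can satisfy~\eqref{eq:boundary}, and~\eqref{eq:mono} with $\e$ added to its right hand side. Then $b_p(X)\le K$.
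\end{lemma}

\begin{proof}
Fix $V$ and $K'>K$. Choose $\eta>0$ such that $\eta\le((K')^p-K^p)d(x,y)^p$ for all distinct $x,y$ in the union of the supports of the measures in $V$. Replace $L_\mu(y)$ by $L_\mu(y)+\eta(1-\mu(y))$. This adds $\eta\sum_y(\mu(y)-\nu(y))^2$ to the right hand side of~\eqref{eq:mono}, which absorbs $\e$ for all distinct $\mu,\nu\in V$ if $\e$ was chosen small enough. The new $L_{\d_x}$ vanishes at $x$ and is at most $(K')^pd(x,\cdot)^p$ on the supports.
\end{proof}

\begin{lemma}[energy estimate]\label{lem:energy}
Let $u_{ij}=u_{ji}\ge0$ and $w_{ir}\ge0$, where $i,j\le n$ and $r\le m$. Suppose that $z_1,\ldots,z_m\in X$ and $\mu_1,\ldots,\mu_n\in\P_X$ satisfy
\begin{equation}\label{eq:harmonic}
\forall\,i\le n,\qquad\sum_ju_{ij}(\mu_j-\mu_i)+\sum_rw_{ir}(\d_{z_r}-\mu_i)=0.
\end{equation}
If~\eqref{eq:boundary} and~\eqref{eq:mono} hold on a set $V$ that contains every $\mu_i$ and $\d_{z_r}$, then
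\begin{multline*}
\frac12\sum_{i,j}u_{ij}d(\B(\mu_i),\B(\mu_j))^p+\sum_{i,r}w_{ir}d(\B(\mu_i),z_r)^p\\
\le K^p\sum_{i,r}w_{ir}\int d(z_r,x)^p\,d\mu_i(x).
\end{multline*}
\end{lemma}

\begin{proof}
By~\eqref{eq:mono} and the symmetry of $(u_{ij})$, the left hand side is at most
$$
\sum_i\Big\langle L_{\mu_i},\sum_ju_{ij}(\mu_j-\mu_i)+\sum_rw_{ir}(\d_{z_r}-\mu_i)\Big\rangle+\sum_{i,r}w_{ir}\langle L_{\d_{z_r}},\mu_i-\d_{z_r}\rangle.
$$
The first sum vanishes by~\eqref{eq:harmonic}. The second equals the desired right hand side by~\eqref{eq:boundary}.
\end{proof}

As in~\cite{Ball}, we will solve~\eqref{eq:harmonic} using Green matrices. For a stochastic matrix $A$ and $\tau>0$, set
\begin{equation}\label{eq:green}
G=G_\tau(A)\eqdef\frac1{1+\tau}\sum_{s=0}^\infty\Big(\frac\tau{1+\tau}\Big)^sA^s,\qquad\text{so that}\quad\tau(A-I)G=G-I.
\end{equation}
Thus $G=\E[A^T]$ for a geometric random variable $T$ with mean $\tau$.

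\section{Proof of Theorem~\ref{thm:char}}

\begin{proof}[Proof that $N_p(X)\le48\,b_p^\rand(X)$]
Fix $K>b_p^\rand(X)$ and $\pi,A,x,t$ as in~\eqref{eq:cotype}. Put $\tau=t/2^p$, $G=G_\tau(A)$ and $\mu_i=\sum_jG_{ij}\d_{x_j}$. By~\eqref{eq:green}, condition~\eqref{eq:harmonic} holds with $u_{ij}=\tau\pi_ia_{ij}$, $z_r=x_r$ and $w_{ir}=\pi_i\mathbf 1_{\{i=r\}}$. By Lemma~\ref{lem:energy}, some realization of the points $y_i=\B(\mu_i)$ satisfies
\begin{equation}\label{eq:green cotype}
\sum_i\pi_id(x_i,y_i)^p+\frac t{2^{p+1}}\En_A(y)\le K^p\,\En_G(x).
\end{equation}

It remains to compare $G$ with the Ces\`aro average, as in~\cite[Sec.~7]{MN13}. Write $\rho(s)=\En_{A^s}(x)^{1/p}$ and $C^p=\frac1t\sum_{r=1}^t\rho(r)^p$. Minkowski's inequality for the stationary chain gives $\rho(s)\le\rho(r)+\rho(|s-r|)$ for all $r,s\ge0$. If $s\le t$, taking the $L_p$ average over $r\in\{1,\ldots,t\}$ yields $\rho(s)\le(1+2^{1/p})C\le3C$. Hence $\rho(s)\le3\lceil s/t\rceil C$ for all $s$. For $k\ge1$ we have
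$$
\Pr[T\ge(k-1)t]=(1+2^p/t)^{-t(k-1)}\le2^{-p(k-1)},
$$
and therefore
$$
\En_G(x)=\E[\rho(T)^p]\le(3C)^p\sum_{k=1}^\infty(k2^{1-k})^p\le4(3C)^p.
$$
Substituting this into~\eqref{eq:green cotype} gives~\eqref{eq:cotype} with $N^p=8\cdot6^pK^p\le(48K)^p$.
\end{proof}

For the converse we first show that~\eqref{eq:cotype} implies the conclusion of Lemma~\ref{lem:energy} for each individual network. Let $S\subseteq X$ be finite, and let $V\subseteq\P_S$ be a finite set containing $V_0\eqdef\{\d_x:x\in S\}$. Call $y:V\to X$ {\em admissible} if $y(\d_x)=x$ for all $x\in S$. Write $h_x(\nu)=\langle d(x,\cdot)^p,\nu\rangle$.

\begin{lemma}\label{lem:network}
Let $N>N_p(X)$. Suppose that $c:V\times V\to[0,\infty)$ is symmetric, vanishes on the diagonal, and satisfies
\begin{equation}\label{eq:balanced}
\forall\,\mu\in V\setminus V_0,\qquad\sum_{\nu\in V}c(\mu,\nu)(\nu-\mu)=0.
\end{equation}
Put $R_x=\sum_\nu c(\d_x,\nu)h_x(\nu)$ and $R=\sum_{x\in S}R_x$. Then
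$$
\inf_{y\ \mathrm{admissible}}\ \sum_{\mu,\nu\in V}c(\mu,\nu)d(y(\mu),y(\nu))^p\le N^pR.
$$
\end{lemma}

\begin{proof}
Write $\deg(\mu)=\sum_\nu c(\mu,\nu)$, and discard the elements of $V\setminus V_0$ of degree zero. Let $t$ be a large integer. The implicit constants in the $O(\cdot)$ notation below are independent of $t$. Set $\pi(\mu)=t$ on $V_0$ and $\pi(\mu)=\deg(\mu)/t$ on $V\setminus V_0$. For $\mu\ne\nu$ define
$$
A(\mu,\nu)=\frac{c(\mu,\nu)}{t\pi(\mu)},
$$
and choose the diagonal entries so that $A$ is stochastic, which is possible for large $t$. Then $A$ is reversible relative to $\pi$. We need not normalize $\pi$, because~\eqref{eq:cotype} is homogeneous in it. Fix an admissible $\xi:V\to S$. By~\eqref{eq:cotype} there is $y:V\to X$ with
\begin{equation}\label{eq:network cotype}
t\sum_{x\in S}d(x,y(\d_x))^p+\sum_{\mu,\nu}c(\mu,\nu)d(y(\mu),y(\nu))^p\le N^p\max_{s\le t}\En_{A^s}(\xi).
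\end{equation}

Fix $s\le t$. Since $\pi(V\setminus V_0)=O(1/t)$ and $\pi$ is stationary, the pairs $(\mu,\nu)\notin V_0\times V_0$ contribute $O(1/t)$ to $\En_{A^s}(\xi)$. The remaining pairs contribute at most
$$
t\sum_{x\in S}(A^sh_x)(\d_x)=t\sum_{x\in S}\sum_{r=0}^{s-1}(A^rg_x)(\d_x),\qquad g_x\eqdef(A-I)h_x,
$$
where we used $h_x(\d_x)=0$. The function $g_x$ vanishes off $V_0$ by~\eqref{eq:balanced}, it is $O(t^{-2})$ on $V_0$, and $g_x(\d_x)=R_x/t^2$. The chain started at $\d_x$ leaves this state within $t$ steps with probability $O(1/t)$. Hence $(A^rg_x)(\d_x)\le t^{-2}(R_x+O(1/t))$ for $r<t$, and so $\En_{A^s}(\xi)\le R+O(1/t)$.

Now~\eqref{eq:network cotype} shows that $d(x,y(\d_x))\to0$ as $t\to\infty$. By Minkowski's inequality, redefining $y(\d_x)$ to be $x$ changes the $p$th root of the second sum in~\eqref{eq:network cotype} by $o(1)$.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:char}]
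Fix $N>N_p(X)$ and a finite $V\subseteq\P_X$. Let $S$ be the union of the supports, and enlarge $V$ so that it contains $V_0$. Consider three convex subsets of the space of symmetric $V\times V$ matrices with zero diagonal. The set $C_1$ is the convex hull of the matrices $(d(y(\mu),y(\nu))^p)$ with $y$ admissible. The set $C_2$ consists of the matrices with nonnegative entries. The set $C_3$ consists of the matrices $(\langle L_\mu-L_\nu,\nu-\mu\rangle)$, where $L_{\d_x}=N^pd(x,\cdot)^p$ and the other $L_\mu$ are arbitrary.

We claim that $0$ lies in the closure of $C_1+C_2-C_3$. Otherwise there is a symmetric matrix $c$ with zero diagonal such that, for the entrywise scalar product,
\begin{equation}\label{eq:separation}
\inf_{Q\in C_1}c\cdot Q+\inf_{Q\in C_2}c\cdot Q>\sup_{Q\in C_3}c\cdot Q,
\end{equation}
all three terms being finite. Thus $c\ge0$ and the second term vanishes. On $C_3$ we have
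$$
c\cdot Q=2\sum_\mu\Big\langle L_\mu,\sum_\nu c(\mu,\nu)(\nu-\mu)\Big\rangle.
$$
This is bounded above only if~\eqref{eq:balanced} holds, in which case it equals $2N^pR$. So~\eqref{eq:separation} contradicts Lemma~\ref{lem:network}.

The claim says that for every $\e>0$ there are functions $L_\mu$ and a random admissible $y$ with $\E\,d(y(\mu),y(\nu))^p\le\langle L_\mu-L_\nu,\nu-\mu\rangle+\e$ for all $\mu,\nu\in V$. By Lemma~\ref{lem:error}, $b_p^\rand(X)\le N$.

Finally, suppose that $\beta$ is a barycenter map that is $\Gamma$-Lipschitz for the Wasserstein $p$ metric. Given a random $\B$, replace $\B(\mu)$ by the image under $\beta$ of its law, and replace $L_\mu$ by $\Gamma^pL_\mu$. This shows that $b_p(X)\le\Gamma b_p^\rand(X)$.
\end{proof}

\section{Concave potentials and the proof of Theorem~\ref{thm:bary}}

In all of our examples the functions $L_\mu$ will be supergradients of a concave function on $\P_X$, as in the theory of proper scoring rules~\cite{Sav}. For a function $\Phi$ on $\P_X$ write
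$$
J_\Phi(\mu,\nu)\eqdef\Phi\Big(\frac{\mu+\nu}2\Big)-\frac{\Phi(\mu)+\Phi(\nu)}2.
$$

\begin{lemma}\label{lem:potential}
Let $\Phi:\P_X\to[0,\infty)$ be concave, with
\begin{equation}\label{eq:size}
\forall\,z\in X,\ \forall\,\mu\in\P_X,\qquad\Phi(\mu)\le K^p\int d(z,x)^p\,d\mu(x).
\end{equation}
Suppose that for every $\e>0$ there is a barycenter map $\B$ such that $d(\B(\mu),\B(\nu))^p\le4J_\Phi(\mu,\nu)+\e$ for all $\mu,\nu\in\P_X$. Then $b_p(X)\le K$.
\end{lemma}

\begin{proof}
Fix a finite $V\subseteq\P_X$ and let $V'=\frac12(V+V)\supseteq V$. The least concave majorant of $\Phi|_{V'}$ on the convex hull of $V'$ is polyhedral, so it has a supergradient at every point. It agrees with $\Phi$ on $V'$, because $\Phi$ is concave. Thus for each $\mu\in V$ there is $L_\mu$ with $\langle L_\mu,\sigma-\mu\rangle\ge\Phi(\sigma)-\Phi(\mu)$ for all $\sigma\in V'$. By~\eqref{eq:size} we have $\Phi(\d_x)=0$, and we may take $L_{\d_x}=K^pd(x,\cdot)^p$. Choosing $\sigma=(\mu+\nu)/2$ gives
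$$
\langle L_\mu,\nu-\mu\rangle+\langle L_\nu,\mu-\nu\rangle\ge4J_\Phi(\mu,\nu).
$$
Now apply Lemma~\ref{lem:error}.
\end{proof}

The next proof adapts the idea of Pisier's renorming theorem~\cite{Pis75}, which is to optimize over all martingales. Inequality~\eqref{eq:pisier} below is a form of~\cite[Lem.~2.1]{MN13}.

\begin{proof}[Proof of Theorem~\ref{thm:bary}]
Let $\mathscr T\subseteq\P_X\times X\times[0,\infty)$ be the smallest set that contains the triples $(\d_x,x,0)$ and is closed under the following operation. Given $(\mu_k,y_k,c_k)\in\mathscr T$ for $k\in\{0,1\}$ and $\lambda_0,\lambda_1\ge0$ with $\lambda_0+\lambda_1=1$, put $y=\beta(\lambda_0\d_{y_0}+\lambda_1\d_{y_1})$ and form the triple
\begin{equation}\label{eq:operation}
\Big(\lambda_0\mu_0+\lambda_1\mu_1,\ y,\ \sum_{k=0}^1\lambda_k\big(c_k+d(y,y_k)^p\big)\Big).
\end{equation}
Every $\mu\in\P_X$ is the first coordinate of some element of $\mathscr T$, by induction on the size of its support. Moreover, every $(\mu,y,c)\in\mathscr T$ satisfies
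\begin{equation}\label{eq:pisier}
\forall\,z\in X,\qquad K^pd(z,y)^p+c\le K^p\int d(z,x)^p\,d\mu(x).
\end{equation}
Indeed, this holds for $(\d_x,x,0)$, and by~\eqref{eq:pbary} it is preserved by~\eqref{eq:operation}.

Define $\Phi(\mu)=\sup\{c:(\mu,y,c)\in\mathscr T\}$. Then $\Phi$ satisfies~\eqref{eq:size} by~\eqref{eq:pisier}, and it is concave by~\eqref{eq:operation}. Given $\e>0$, choose for each $\mu$ a triple $(\mu,\B(\mu),c)\in\mathscr T$ with $c\ge\Phi(\mu)-\e$, taking $(\d_x,x,0)$ when $\mu=\d_x$. Apply~\eqref{eq:operation} with $\lambda_0=\frac12$ to the triples chosen for $\mu$ and $\nu$. For the resulting point $y$ we get
$$
J_\Phi(\mu,\nu)+\e\ge\frac{d(y,\B(\mu))^p+d(y,\B(\nu))^p}2\ge\frac{d(\B(\mu),\B(\nu))^p}{2^p}.
$$
Lemma~\ref{lem:potential}, applied to $2^{p-2}\Phi$, gives $b_p(X)\le2K$.
\end{proof}

For Banach spaces the following variant will be more convenient.

\begin{lemma}\label{lem:convex}
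Let $\B$ be a barycenter map. Suppose that for every $z\in X$ there is a convex function $c_z:\P_X\to[0,\infty)$ such that $c_z(\d_x)\le K^pd(x,z)^p$ for all $x\in X$, and $d(\B(\mu),\B(\nu))^p\le-4J_{c_z}(\mu,\nu)$ for all $\mu,\nu\in\P_X$. Then $b_p(X)\le K$.
\end{lemma}

\begin{proof}
The function $\Phi_z(\mu)=\int c_z(\d_x)\,d\mu(x)-c_z(\mu)$ is concave, and $0\le\Phi_z(\mu)\le K^p\int d(x,z)^p\,d\mu(x)$. Hence $\Phi=\inf_z\Phi_z$ is concave and satisfies~\eqref{eq:size}. For every $z$,
$$
\Phi_z\Big(\frac{\mu+\nu}2\Big)\ge\frac{\Phi(\mu)+\Phi(\nu)}2+\frac14d(\B(\mu),\B(\nu))^p.
$$
Take the infimum over $z$ and apply Lemma~\ref{lem:potential}.
\end{proof}

\section{Proof of Theorem~\ref{thm:vN}}

We regard the elements of $\M_*$ as functionals on $\M$. Let $H\subseteq\M_*$ be the real subspace of hermitian functionals, namely those that are real on self-adjoint elements. The norm of a hermitian functional is its supremum over the self-adjoint contractions. Every $w\in\M_*$ can be written uniquely as $w=w'+iw''$ with $w',w''\in H$, and $\|w'\|,\|w''\|\le\|w\|$.

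For $\xi\in\M_*$ define
$$
\mathsf n(\xi)\eqdef\|\xi\|-\tfrac12\im\xi(1).
$$
Then $\mathsf n(\xi)\ge\frac12\|\xi\|$, and $\mathsf n(\xi)=\|\xi\|$ when $\xi\in H$. For $\mu\in\P_H$ set
$$
\Psi(\mu)\eqdef\inf_{w\in\M_*}\int\mathsf n(w-x)\,d\mu(x).
$$
This function is concave, being an infimum of affine functions, and
\begin{equation}\label{eq:Psi size}
\forall\,z\in H,\qquad0\le\Psi(\mu)\le\int\|x-z\|\,d\mu(x).
\end{equation}
The linear term in $\mathsf n$ pushes $w$ away from $H$. Thus $w''$ acts as a scale parameter that is estimated together with the location $w'$, much as in Huber's robust estimators~\cite{Hub}. The use of the elements $1+isk$ below is familiar from the theory of complex uniform convexity~\cite{DGT}.

\begin{lemma}\label{lem:vN}
There is a barycenter map $\B:\P_H\to H$ such that
$$
\forall\,\mu,\nu\in\P_H,\qquad\|\B(\mu)-\B(\nu)\|^2\le64\,\Psi\Big(\frac{\mu+\nu}2\Big)J_\Psi(\mu,\nu).
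$$
\end{lemma}

\begin{proof}
Fix $\mu\in\P_H$. For all $w\in\M_*$ and $s\in\R$ we have
$$
\tfrac12\im w(1)+s\Psi(\mu)\le\int\|w-sx\|\,d\mu(x).
$$
For $s>0$ this follows from the definition of $\Psi$. For $s\le0$ it follows from $\Psi\ge0$ and $\im w(1)=\im(w-sx)(1)$. The left hand side therefore defines a real linear functional of norm at most $1$ on the subspace of $L_1(\mu;\M_*)$ that consists of the functions $x\mapsto w-sx$. By the Hahn--Banach theorem there are contractions $U_x\in\M$, indexed by the support of $\mu$, such that
\begin{equation}\label{eq:dual U}
\forall\,w\in\M_*,\qquad\int\re\,(w-x)(U_x)\,d\mu(x)=\tfrac12\im w(1)+\Psi(\mu).
\end{equation}
Comparing the parts that are linear in $w$, we see that
\begin{equation}\label{eq:mean U}
\int U_x\,d\mu(x)=-\frac i2\cdot1.
\end{equation}
Define $\B(\mu)\in H$ to be the hermitian part of the normal functional $a\mapsto2\int x(iU_xa)\,d\mu(x)$. So, for self-adjoint $k\in\M$,
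$$
\B(\mu)(k)=2\int\re x(iU_xk)\,d\mu(x).
$$
If $\mu=\d_x$ then $U_x=-i/2$, and hence $\B(\d_x)=x$.

For $w\in\M_*$ let $\e_\mu(w)=\int\mathsf n(w-x)\,d\mu(x)-\Psi(\mu)\ge0$. By~\eqref{eq:dual U},
$$
\e_\mu(w)=\int\big(\|w-x\|-\re\,(w-x)(U_x)\big)\,d\mu(x).
$$
Let $k\in\M$ be a self-adjoint contraction and let $s\in\R$. Then $\|U_x(1+isk)\|\le\sqrt{1+s^2}\le1+s^2/2$. Evaluating $w-x$ at this element and integrating, we obtain
$$
s\int\re\,(w-x)(iU_xk)\,d\mu(x)\le\e_\mu(w)+\frac{s^2}2\int\|w-x\|\,d\mu(x).
$$
By~\eqref{eq:mean U}, the integral on the left equals $\frac12(w'-\B(\mu))(k)$. The integral on the right is at most $2(\e_\mu(w)+\Psi(\mu))$. Optimizing over $s$ and $k$ gives
\begin{equation}\label{eq:stability}
\|w'-\B(\mu)\|\le4\sqrt{\e_\mu(w)\big(\e_\mu(w)+\Psi(\mu)\big)}.
\end{equation}

Now fix $\mu,\nu\in\P_H$ and put $\sigma=(\mu+\nu)/2$. Then
\begin{align*}
\e_\mu(w)+\e_\nu(w)&=2\e_\sigma(w)+2J_\Psi(\mu,\nu),\\
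\e_\mu(w)+\Psi(\mu)+\e_\nu(w)+\Psi(\nu)&=2\e_\sigma(w)+2\Psi(\sigma).
\end{align*}
Add the estimates~\eqref{eq:stability} for $\mu$ and $\nu$ and use the Cauchy--Schwarz inequality to get
$$
\|\B(\mu)-\B(\nu)\|\le8\sqrt{\big(\e_\sigma(w)+J_\Psi(\mu,\nu)\big)\big(\e_\sigma(w)+\Psi(\sigma)\big)}.
$$
The lemma follows, since $\inf_w\e_\sigma(w)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vN}]
For $z\in H$ put $h_z(\mu)=2\int\|x-z\|\,d\mu(x)-\Psi(\mu)$. This function is convex, and $h_z\ge\Psi\ge0$ by~\eqref{eq:Psi size}. Hence $c_z=8h_z^2$ is convex, and $c_z(\d_x)=32\|x-z\|^2$. With $\sigma=(\mu+\nu)/2$ and $J=J_\Psi(\mu,\nu)$ we have $\frac12(h_z(\mu)+h_z(\nu))=h_z(\sigma)+J$. Consequently,
$$
-4J_{c_z}(\mu,\nu)\ge32\big((h_z(\sigma)+J)^2-h_z(\sigma)^2\big)\ge64\Psi(\sigma)J.
$$
Lemmas~\ref{lem:vN} and~\ref{lem:convex} show that $b_2(H)\le\sqrt{32}$.

The same bound holds for $(H\oplus H)_2$. Indeed, if $\mu$ has marginals $\mu^1$ and $\mu^2$, take $\B(\mu)=(\B(\mu^1),\B(\mu^2))$ and $L_\mu(x,y)=L_{\mu^1}(x)+L_{\mu^2}(y)$. The bijection $w\mapsto(w',w'')$ has distortion at most $2$, so $b_2(\M_*)\le2\sqrt{32}<12$.
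\end{proof}

\section{Proof of Theorem~\ref{thm:lattice}}

Any finitely many elements of a Banach lattice lie in an ideal that is lattice isomorphic to a $C(\Omega)$ space, by Kakutani's theorem. This gives meaning to expressions such as $\sqrt{ab}$, and it lets us check the lattice inequalities below in the scalar case; see~\cite[Sec.~1.d]{LT}. For $q>2$, the proof of the next lemma follows that of Pisier's factorization theorem for $(q,1)$-summing operators~\cite{Pis86}.

\begin{lemma}\label{lem:renorm}
A Banach lattice of Rademacher cotype $q\in[2,\infty)$ has an equivalent lattice norm such that, for some $C<\infty$,
$$
0\le b\le a\implies\big\|\sqrt{ab}\big\|^q\le C\big(\|a+b\|^q-\|a\|^q\big).
$$
\end{lemma}

\begin{proof}
A lattice of cotype $2$ is $2$-concave, so it has an equivalent lattice norm with $\|u\|^2+\|v\|^2\le\|\sqrt{u^2+v^2}\|^2$ for all $u,v$; see~\cite[Thm.~1.f.16 and Prop.~1.d.8]{LT}. Since $a^2+ab\le(a+b)^2$, the case $q=2$ follows with $C=1$.

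Let $q>2$. The lattice does not contain $c_0$, so it is order complete and each of its bands is a projection band~\cite[Sec.~1.a]{LT}. Replace the norm of $x$ by the supremum of $(\sum_i\|P_ix\|^q)^{1/q}$ over all finite families of pairwise disjoint band projections. This is a lattice norm, and by cotype $q$ it is equivalent to the original one. The new norm satisfies $\|Px\|^q+\|x-Px\|^q\le\|x\|^q$ for every band projection $P$.

We may assume that $\|a\|=1$. Choose a positive functional $\varphi$ with $\|\varphi\|=\varphi(a)=1$. Then
\begin{equation}\label{eq:gain}
\|a+b\|^q-1\ge(1+\varphi(b))^q-1\ge q\varphi(b),
\end{equation}
and for every band projection $P$,
\begin{equation}\label{eq:band}
\|Pa\|^q\le1-\|a-Pa\|^q\le1-(1-\varphi(Pa))^q\le q\varphi(Pa).
\end{equation}
Let $P_k$ be the projection onto the band generated by $(b-4^{-k}a)_+$. These projections increase with $k$, and $P_0=0$. Also, $P_ka\le4^kb$ and $(I-P_k)b\le4^{-k}(I-P_k)a$. Decomposing along the bands of the projections $P_k-P_{k-1}$ gives $\sqrt{ab}\le\sum_{k=1}^n2^{1-k}P_ka+2^{-n}a$ for every $n$. By~\eqref{eq:band},
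$$
\big\|\sqrt{ab}\big\|\le(q\varphi(b))^{1/q}\sum_{k=1}^\infty2^{1-k}4^{k/q}.
$$
The series converges because $q>2$. Now use~\eqref{eq:gain}.
\end{proof}

\begin{proof}[Proof that cotype $q$ suffices]
Equip the lattice $X$ with the norm of Lemma~\ref{lem:renorm}. Let $\med(x,y,z)=(x\wedge y)\vee(y\wedge z)\vee(z\wedge x)$, and for $\mu\in\P_X$ define two elements of $X$ by
$$
\B(\mu)=\iiint\med(x,y,z)\,d\mu(x)\,d\mu(y)\,d\mu(z),\quad\Psi(\mu)=\frac12\iint|x-y|\,d\mu(x)\,d\mu(y).
$$
The map $\B$ is the expected median that is used for $\ell_1$ in~\cite{OAI}. Write $\sigma=(\mu+\nu)/2$ and $J=J_\Psi(\mu,\nu)$. We claim that $\Psi$ is concave with respect to the order of $X$, and that
\begin{equation}\label{eq:median}
0\le J\le\Psi(\sigma),\qquad|\B(\mu)-\B(\nu)|\le6\sqrt{\Psi(\sigma)J}.
\end{equation}

It suffices to check this when $X=\R$. Let $F(s)=\mu((s,\infty))$, $G(s)=\nu((s,\infty))$ and $Q=(F+G)/2$, and put $\phi(r)=3r^2-2r^3$. Then
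$$
\Psi(\mu)=\int_\R F(1-F),\quad J=\frac14\int_\R(F-G)^2,\quad\B(\mu)-\B(\nu)=\int_\R\big(\phi(F)-\phi(G)\big).
$$
The concavity of $\Psi$ follows, and $J\le\Psi(\sigma)$ because $\Psi\ge0$. Since $\phi'(r)=6r(1-r)$ is concave and nonnegative on $[0,1]$, we have $|\phi(F)-\phi(G)|\le6|F-G|Q(1-Q)$. The Cauchy--Schwarz inequality and the bound $Q(1-Q)\le\frac14$ now give~\eqref{eq:median}.

For $z\in X$ put $h_z(\mu)=2\int|x-z|\,d\mu(x)-\Psi(\mu)\in X$. This map is convex with respect to the order, and $h_z\ge\Psi\ge0$. Hence $c_z=6^qC\|h_z\|^q$ is convex, and $c_z(\d_x)=12^qC\|x-z\|^q$. As $\frac12(h_z(\mu)+h_z(\nu))=h_z(\sigma)+J$, Lemma~\ref{lem:renorm} and~\eqref{eq:median} yield
\begin{align*}
-J_{c_z}(\mu,\nu)&\ge6^qC\big(\|h_z(\sigma)+J\|^q-\|h_z(\sigma)\|^q\big)\\
&\ge6^q\big\|\sqrt{h_z(\sigma)J}\big\|^q\ge\|\B(\mu)-\B(\nu)\|^q.
\end{align*}
By Lemma~\ref{lem:convex} we have $b_q(X)<\infty$, and Theorem~\ref{thm:char} applies.
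\end{proof}

The remaining implication holds in every Banach space.

\begin{lemma}\label{lem:rademacher}
A real Banach space $X$ with metric Markov cotype $q\in[2,\infty)$ has Rademacher cotype $q$.
\end{lemma}

\begin{proof}
Fix $N>N_q(X)$ and $v_1,\ldots,v_n\in X$. Let $W=(W_1,\ldots,W_n)$ be the position after $n$ steps of the simple random walk on $\mathbb Z^n$ started at $0$, and put $\rho^q=\E\|\sum_kW_kv_k\|^q$. Consider the simple random walk on $\{1,\ldots,m\}^n$ in which steps that would leave the box are suppressed. Apply~\eqref{eq:cotype} to it with $t=n$ and $x_a=\sum_ka_kv_k$. As $m\to\infty$ the boundary has a negligible effect on the right hand side. Since the unrestricted walk is a martingale, the right hand side is at most $N^q\rho^q+o(1)$. Writing $y_a=x_a+r_a$, we obtain
$$
\frac1{m^n}\sum_a\|r_a\|^q+\frac1{m^n}\sum_{k=1}^n\sum_{a:\,a_k<m}\|v_k+r_{a+e_k}-r_a\|^q\le N^q\rho^q+o(1).
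$$
The average of $r_{a+e_k}-r_a$ over $\{a:a_k<m\}$ telescopes to two faces of the box. By H\"older's inequality and the bound on the first sum, its norm is $O(m^{1/q-1})$. Jensen's inequality therefore gives, as $m\to\infty$,
\begin{equation}\label{eq:poisson}
\sum_{k=1}^n\|v_k\|^q\le N^q\,\E\Big\|\sum_{k=1}^nW_kv_k\Big\|^q.
\end{equation}

Each $|W_k|$ is dominated by a binomial random variable with parameters $n$ and $1/n$. So $\E|W_k|^r\le C_r$ for every $r$, with $C_r$ independent of $n$. In particular $\E\max_k|W_k|^q\le\sqrt{nC_{2q}}$, and~\eqref{eq:poisson} shows that $X$ does not contain the spaces $\ell_\infty^n$ uniformly. By the Maurey--Pisier theorem~\cite{MP}, $X$ has finite cotype, and hence so does $L_q(X)$.

By a theorem of Maurey~\cite[Thm.~11.14]{DJT} and the Pietsch domination theorem, there are $r\in(q,\infty)$ and $C<\infty$, depending only on $X$ and $q$, with the following property. For every operator $T:\ell_\infty^n\to L_q(X)$ there is a probability vector $\lambda$ such that $\|T\alpha\|^r\le C^r\|T\|^r\sum_k\lambda_k|\alpha_k|^r$ for all $\alpha$. Take $T\alpha=\sum_k\epsilon_k\alpha_kv_k$, where the $\epsilon_k$ are independent random signs. The contraction principle gives $\|T\|=\|\sum_k\epsilon_kv_k\|_{L_q(X)}$. The law of $W$ is invariant under changes of sign of the coordinates, so
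$$
\rho=(\E\|TW\|^q)^{1/q}\le(\E\|TW\|^r)^{1/r}\le CC_r^{1/r}\|T\|.
$$
Together with~\eqref{eq:poisson}, this is the cotype $q$ inequality.
\end{proof}

\section{Proof of Theorem~\ref{thm:powers}}

We may assume that $\gamma=\gamma_+(A,d^p)$ is finite. Fix a finite $N>N_p(X)$ and $f,g:\{1,\ldots,n\}\to X$. Let $(Z_s)_{s\ge0}$ be the Markov chain with transition matrix $A$ and uniform initial distribution. Write $\|\cdot\|_p$ for the $L_p$ norm of a random variable, and put $D=\|d(f(Z_0),g(Z_t))\|_p$.

For $s\le t$, let $W$ be obtained by running an independent copy of the chain for $t-s$ steps from $Z_s$. By reversibility, both $(Z_0,W)$ and $(Z_{2s},W)$ have the law of $(Z_0,Z_t)$. The triangle inequality through $g(W)$ gives $\|d(f(Z_0),f(Z_{2s}))\|_p\le2D$. Applying~\eqref{eq:cotype} to the matrix $A^2$, we therefore obtain $y:\{1,\ldots,n\}\to X$ with
$$
\|d(f(Z_0),y(Z_0))\|_p\le2ND,\qquad\|d(y(Z_0),y(Z_2))\|_p\le2NDt^{-1/p}.
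$$
For each $j$, let $y'(j)$ minimize $\sum_ia_{ij}d(y(i),\cdot)^p$ among the values of $y$. A minimum is at most an average, so $\|d(y(Z_0),y'(Z_1))\|_p\le\|d(y(Z_0),y(Z_2))\|_p$.

Let $U,U'$ be independent and uniformly distributed on $\{1,\ldots,n\}$. By the definition of $\gamma$ we have $\|d(y(U),y'(U'))\|_p\le2ND(\gamma/t)^{1/p}$. Hence $\|d(y(U),y(U'))\|_p\le4ND(\gamma/t)^{1/p}$, and so
$$
\|d(f(U),f(U'))\|_p\le4ND\big(1+(\gamma/t)^{1/p}\big).
$$
Taking $U$ independent of $(Z_0,Z_t)$ shows that $\|d(f(U),g(U'))\|_p$ exceeds this bound by at most $D$. Since $N\ge\frac12$ by Theorem~\ref{thm:char}, we conclude that $\gamma_+(A^t,d^p)^{1/p}\le10N\max\{1,(\gamma/t)^{1/p}\}$. \qed

\section{Proof of Theorem~\ref{thm:ext}}

The scheme of~\cite{Ball,MN13} is to find, for each weighting of the pairs of points, an extension that is Lipschitz on average with respect to these weights. We follow it up to inequality~\eqref{eq:walras} below. In~\cite{MN13} such extensions are then averaged, and this is where the $W_p$ hypothesis enters. We show instead that one suitably chosen weighting already yields a Lipschitz extension. The fixed point argument is the one used for the excess demand lemma of Gale, Nikaid\^o and Debreu~\cite{Deb}.

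\begin{proof}[Proof of Theorem~\ref{thm:ext}]
Write $S\cap Z=\{z_1,\ldots,z_m\}$, $S\setminus Z=\{x_1,\ldots,x_n\}$ and $T=f(S\cap Z)$. We may assume that $n\ge1$, $|T|\ge2$ and $\|f\|_\Lip=1$. Put $M=M_p(X)\ge1$. Choose $K>b_p(Y)$ so close to $b_p(Y)$ that
$$
\Lambda\eqdef(2\cdot3^{p-1})^{1/p}MK<3Mb_p(Y).
$$

Let $E$ be the set of two-element subsets of $S$ that are not contained in $Z$. Given weights $H\in(0,\infty)^E$, put $u_{ij}=H_{\{x_i,x_j\}}$ for $i\ne j$, $u_{ii}=0$ and $w_{ir}=H_{\{x_i,z_r\}}$. The linear system
\begin{equation}\label{eq:system}
\forall\,i\le n,\qquad\sum_ju_{ij}(\mu_j-\mu_i)+\sum_rw_{ir}(\d_{f(z_r)}-\mu_i)=0
\end{equation}
is strictly diagonally dominant. So it has a unique solution $\mu_i=\mu_i(H)$, which depends continuously on $H$.

To compute the solution, put $w_i=\sum_rw_{ir}$. For large $\tau$ there is a stochastic matrix $A$ with off-diagonal entries $a_{ij}=u_{ij}/(\tau w_i)$, and it is reversible relative to the weights $(w_i)$. With $G=G_\tau(A)$, identity~\eqref{eq:green} gives
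$$
\mu_i=\sum_{j,s}G_{ij}\frac{w_{js}}{w_j}\d_{f(z_s)}\in\P_T.
$$
Bound $d_Y(f(z_r),f(z_s))$ by the length of the path $z_r,x_i,x_j,z_s$ in $X$, and use $\sum_iw_iG_{ij}=w_j$. This gives
\begin{multline*}
\sum_{i,r}w_{ir}\int d_Y(f(z_r),y)^p\,d\mu_i(y)\\
\le3^{p-1}\Big(2\sum_{i,r}w_{ir}d_X(x_i,z_r)^p+\sum_{i,j}w_iG_{ij}d_X(x_i,x_j)^p\Big).
\end{multline*}
The geometric distribution in~\eqref{eq:green} has mean $\tau$, so by Markov type the last sum is at most $M^p\sum_{i,j}u_{ij}d_X(x_i,x_j)^p$.

Suppose now that $\B$ and $L$ satisfy~\eqref{eq:boundary} and~\eqref{eq:mono} on a set that contains the $\mu_i(H)$ and the point masses of $T$. Define $F_H:S\to Y$ by $F_H(x_i)=\B(\mu_i(H))$ and $F_H(z_r)=f(z_r)$, and define $g(H)\in\R^E$ by
$$
g_{\{a,b\}}(H)=d_Y(F_H(a),F_H(b))^p-\Lambda^pd_X(a,b)^p.
$$
Lemma~\ref{lem:energy} and the preceding estimates show that
\begin{equation}\label{eq:walras}
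H\cdot g(H)\le0.
\end{equation}

Fix $\eta\in(0,1/|E|)$ and let $\Delta=\{H\in[\eta,1]^E:\sum_eH_e=1\}$. For $H\in\Delta$, equation~\eqref{eq:system} implies that $\mu_i(H)$ gives mass at least $\eta$ to every point of $T$. Given $\rho>0$, choose a finite $\rho$-dense subset $\mathcal N$ of $\Delta$, and apply Definition~\ref{def:mono} to
$$
V=\{\mu_i(H):i\le n,\ H\in\mathcal N\}\cup\{\d_y:y\in T\}.
$$
Then $g$ is defined on $\mathcal N$ and satisfies~\eqref{eq:walras} there.

We next show that $g$ has a bound and a modulus of continuity that do not depend on $\rho$. Let $\mu=\mu_i(H)\in V$. This is not a point mass, so by adding a constant to $L_\mu$ we may assume that $\langle L_\mu,\mu\rangle=0$. Put $D=K^p\diam(T)^p$. By~\eqref{eq:mono} with $\nu=\d_y$,
$$
\forall\,y\in T,\qquad0\le d_Y(\B(\mu),y)^p\le L_\mu(y)+D.
$$
Thus $L_\mu\ge-D$ on $T$. Since $\langle L_\mu,\mu\rangle=0$ and $\mu(y)\ge\eta$, it follows that $|L_\mu|\le D/\eta$ on $T$. Hence any two such measures $\mu,\nu$ satisfy
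$$
\max_{y\in T}d_Y(\B(\mu),y)^p\le\frac{2D}\eta,\qquad d_Y(\B(\mu),\B(\nu))^p\le\frac{2D}\eta\sum_{y\in T}|\mu(y)-\nu(y)|.
$$
The maps $H\mapsto\mu_i(H)$ are uniformly continuous on $\Delta$, so the assertion follows.

Let $\{\psi_H\}_{H\in\mathcal N}$ be a continuous partition of unity on $\Delta$, with $\psi_H$ supported in the ball of radius $2\rho$ about $H$. Put $\tilde g=\sum_H\psi_Hg(H)$. Apply Brouwer's theorem to the map that sends $Q\in\Delta$ to the point of $\Delta$ nearest to $Q+\tilde g(Q)$. A fixed point $Q^*$ satisfies
$$
\forall\,Q\in\Delta,\qquad Q\cdot\tilde g(Q^*)\le Q^*\cdot\tilde g(Q^*).
$$
Choose $H\in\mathcal N$ with $\psi_H(Q^*)>0$. As $\rho\to0$ with $\eta$ fixed, we have $Q^*-H\to0$ and $\tilde g(Q^*)-g(H)\to0$, while $g$ remains bounded. By~\eqref{eq:walras}, if $\rho$ is small enough then $Q\cdot g(H)\le\eta$ for all $Q\in\Delta$.

Given $e\in E$, let $Q\in\Delta$ have all of its other coordinates equal to $\eta$. Every coordinate of $g(H)$ is at least $-\Lambda^p\diam(S)^p$, so
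$$
\big(1-(|E|-1)\eta\big)g_e(H)\le\eta+|E|\eta\Lambda^p\diam(S)^p.
$$
If $\eta$ is small enough, it follows that $d_Y(F_H(a),F_H(b))\le3Mb_p(Y)d_X(a,b)$ for all $\{a,b\}\in E$. The same holds for $a,b\in S\cap Z$, because $3Mb_p(Y)\ge1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ext}]
Fix $z_0\in Z$. For every finite $S\subseteq X$ containing $z_0$, let $F_S$ be given by Theorem~\ref{thm:ext}. For each $x\in X$ the points $F_S(x)$, where $S\ni x$, form a bounded set. Take their limit along an ultrafilter that refines the order filter of inclusion. In the first case the limit is taken in $Y$. In the second case it is taken in the weak$^*$ topology of $Y^{**}$, and then projected onto $Y$. This gives the required extension.

A norm one projection from the bidual exists for preduals of von Neumann algebras~\cite[Thm.~III.2.14]{Tak}, and for Banach lattices that do not contain $c_0$~\cite[Thm.~1.c.4]{LT}. It remains to combine Theorems~\ref{thm:char}, \ref{thm:vN} and~\ref{thm:lattice} with the estimates $M_2(\ell_2)=1$ from~\cite{Ball} and $M_2(L_r)\lesssim\sqrt r$ from~\cite{NPSS}.
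\end{proof}

\begin{remark}\label{rem:sphere}
Equip $S^2\subseteq\R^3$ with the Euclidean metric. There is no continuous retraction of $\R^3$ onto $S^2$, so $b_2(S^2)=\infty$ by Corollary~\ref{cor:ext}. To see that $N_2(S^2)<\infty$ we use the random projection of Hardt and Lin~\cite{HL}. Let $a$ be uniformly distributed in the ball of radius $\frac12$ about the origin, and let $P_a(y)$ be the point at which the ray from $a$ through $y$ meets $S^2$. Then $P_a$ is the identity on $S^2$, and $|P_a(y)-P_a(y')|\lesssim|y-y'|/|y-a|$. Since $\sup_y\E|y-a|^{-2}<\infty$ in $\R^3$, we get $\E|P_a(y)-P_a(y')|^2\lesssim|y-y'|^2$. Given $x_1,\ldots,x_n\in S^2$, find $y_1,\ldots,y_n\in\R^3$ satisfying~\eqref{eq:cotype} and apply $P_a$ for a suitable $a$. This shows that $N_2(S^2)\lesssim N_2(\R^3)<\infty$. In particular, $b_p(Y)$ cannot be replaced by $N_p(Y)$ in Theorem~\ref{thm:ext}.
\end{remark}

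\end{document}
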